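\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\C{{\bf C}}\def\R{{\bf R}}
\def\O{\mathcal{O}}\def\M{\mathcal{M}}\def\X{\mathcal{X}}
\def\E{\mathcal{E}}\def\F{\mathcal{F}}\def\J{\mathcal{J}}
\def\hL{\widehat{\Lambda}}\def\vir{{\rm vir}}\def\eu{\mathrm{e}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\disc}{disc}

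\title{Noether--Lefschetz cycles on powers of the universal K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Noether--Lefschetz divisors on the moduli of K3 surfaces, weighted by harmonic tensors in the extra divisor class, are the Fourier coefficients of a cusp form with values in a Chow group. From this, we deduce the conjecture of Pandharipande and Yin that the tautological Chow ring of every power of the universal K3 surface is finite-dimensional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation.}
A moduli space $\M_\Lambda$ of lattice polarised K3 surfaces contains infinitely many Noether--Lefschetz loci, yet their classes span a finite-dimensional subspace of the Chow ring. The reason is that they are the coefficients of modular forms. For divisors this is due to Borcherds (\cite{Bo}), and in higher codimension to Zhang and Bruinier--Raum (\cite{Zh}, \cite{BR}). Pandharipande and Yin (\cite{PY}) proved that these loci generate the strict tautological ring of $\M_\Lambda$, which is therefore finite-dimensional.

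In the same article, they defined tautological rings for the powers $\X_\Lambda^n$ of the universal surface, and conjectured that these are finite-dimensional too. Here a new kind of cycle appears. Over a Noether--Lefschetz divisor the surface acquires an extra divisor class $x$, and one can push $x\times\cdots\times x$ forward to $\X_\Lambda^n$. In cohomology, such cycles with coefficients are modular by the work of Funke and Millson (\cite{FM}), on which Bergeron and Li built their study of tautological classes (\cite{BL}). In the Chow ring, the required rational equivalences take place on the total space $\X_\Lambda^n$, and Borcherds products, which are functions on the base, do not supply them.

\subsection{Main results.}
In this article, we construct these rational equivalences. Let $\Lambda$ be an even lattice of signature $(1,21-b)$, and let $\X_\Lambda\to\M_\Lambda$ be the universal quasi-polarised K3 surface whose Picard lattice contains $\Lambda$ primitively. For $m>0$ and $\mu\in\Lambda^\vee/\Lambda$, we define a class
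\[ Z_k(m,\mu)\in A^{k+1}(\X_\Lambda^k) \]
by pushing forward the harmonic part of $x^{\times k}$ from the Noether--Lefschetz divisor on which $x$ has square $-2m$ and coset $\mu$ (Definition \ref{cycles}).

\begin{thma}[Theorem \ref{modularity}]\label{a}
Let $b\geq 3$ and $k\geq 1$. The series
\[ \sum_{m,\mu} Z_k(m,\mu)\,q^m\,\mathfrak e_\mu \]
is a cusp form of weight $b/2+k$ for the Weil representation of $\Lambda$, with values in the rational Chow group $A^{k+1}(\X_\Lambda^k)$.
\end{thma}

As an application, we prove the conjecture of Pandharipande and Yin. Noether--Lefschetz loci are indexed here by abstract lattices, as in the modularity theorems above (see Remark \ref{comparePY}).

\begin{thma}[Theorem \ref{finite}]\label{b}
For every $\Lambda$ and every $n$, the tautological ring $R^*(\X_\Lambda^n)\subset A^*(\X_\Lambda^n)$ is a finite-dimensional $\Q$-vector space.
\end{thma}

Our relations come from virtual localisation on Quot schemes of rank two subsheaves. This source of relations on the moduli of K3 surfaces was introduced by Marian, Oprea and Pandharipande (\cite{MOP}). We compute only one extremal term of each relation, by the reduction to curves of \cite{OP}. That term is a power of $\sqrt{1+4z}$, and the relations force it to be a polynomial in $z$; a similar mechanism underlies the superconformal simple type property of \cite{MMP} and \cite{GNY}. The outcome is that certain $q$-series of weight about $N$ vanish to order at most about $N/8$.

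This falls short of the bound $N/12$ which holds for modular forms. To close the gap, we apply it to blow-ups of the K3 surface, chosen so that the relevant lattice is even and unimodular. They play the role of Borcherds' embedding trick. Since $1/8<2/12$, counting dimensions then gives modularity. The idea that dimension bounds can force a formal series to be modular is taken from \cite{BR}.

\subsection{Structure of the paper.}
In \S\ref{prelim}, we define the cycles and recall what we need on modular forms and Hilbert schemes. In \S\ref{blowups}, we introduce the blown-up surfaces and their $q$-series, whose order of vanishing is bounded in \S\ref{quot}. We deduce Theorem \ref{a} in \S\ref{secmod} and Theorem \ref{b} in \S\ref{sectaut}. The extremal term is computed in Appendix \ref{app}.

\section{Preliminaries}\label{prelim}

\subsection{Intersection theory}\label{conv}
We use rational Chow groups of Deligne--Mumford stacks of finite type over $\C$, and extend scalars to $\C$ when convenient. The stacks need not be separated, and our families of surfaces are smooth proper algebraic spaces which need not be projective. Powers and external products are taken over the base.

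Chern classes of perfect complexes, virtual pull-backs, excess intersection and Riemann--Roch are available in this generality by \cite{Kh}, and so is the localisation formula of \cite{GP}, by \cite{AKLPR}. The usual expressions for the Segre classes and the equivariant Euler class of a perfect complex remain valid. Indeed, they can be checked on proper generically finite covers of integral stacks. Taking a finite cover by a scheme and blowing up the complements of the members of an affine covering, we reach a scheme with an ample family of line bundles, on which perfect complexes have global resolutions.

For a perfect complex $V$, we write $\eu_t(V)=\sum_j c_j(V)\,t^{\rk V-j}$.

\subsection{Moduli of K3 surfaces}\label{moduli}
Fix $\Lambda$ as above and $H\in\Lambda$ with $H^2>0$. Let $\M_\Lambda$ be the stack of K3 surfaces $X$ with a primitive embedding $\Lambda\subset\Pic X$ for which $H$ is nef. It is smooth of dimension $b-2$. Let $\pi:\X_\Lambda\to\M_\Lambda$ be the universal surface, and set
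\[ \lambda=c_1(\pi_*\omega_\pi),\qquad o=c_2(T_\pi)/24 . \]

Let $D$ be a section of the relative Picard space over some base. The determinant of $R\pi_*(D\otimes(\O-\Omega^1_\pi+\Omega^2_\pi))$ has weight $24$ in $D$. Trivialising it, we represent $D$ by a line bundle on a $\mu_{24}$-gerbe over the base. Since the gerbe does not affect rational Chow groups, we omit it from the notation. By Riemann--Roch, the first Chern class $\bar D$ of this line bundle satisfies $\pi_*(o\bar D)=0$. In particular, $\bar D$ is additive in $D$.

A primitive inclusion $\Lambda\subset\Lambda'$ gives a finite unramified map $\iota:\M_{\Lambda'}\to\M_\Lambda$, called a Noether--Lefschetz locus. By the deformation theory of line bundles, its normal bundle is $\Hom(\Lambda'/\Lambda,R^2\pi_*\O)$.

\begin{definition}\label{taut}
The ring $R^*(\X^n_\Lambda)$ is the $\Q$-subalgebra of $A^*(\X^n_\Lambda)$ generated by the classes $\iota_*\gamma$, where $\Lambda'\supset\Lambda$ is arbitrary and $\gamma\in A^*(\X^n_{\Lambda'})$ is a product of diagonals, of pull-backs from the factors of $o$ and of $\bar L$ with $L\in\Lambda'$, and of pull-backs from the base of $\lambda$ and of the $\kappa$-classes $\pi_*(\bar L_1\cdots\bar L_a\,o^c)$.
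\end{definition}

The fibre product of two Noether--Lefschetz loci is a finite disjoint union of such loci, indexed by the saturation of the sum of the two lattices. Its excess bundle is a sum of copies of $R^2\pi_*\O$. Hence the classes $\iota_*\gamma$ span $R^*(\X^n_\Lambda)$ as a vector space.

\begin{remark}\label{comparePY}\leavevmode
\begin{enumerate}
\item In \cite{PY}, divisor classes are normalised using Gromov--Witten theory. They differ from ours by $\kappa$-divisors, which are combinations of Noether--Lefschetz divisors by \cite[Theorem 1]{PY}. Thus the strict tautological classes of \emph{op.~cit.} lie in our ring.
\item The locus $\M_{\Lambda'}$ depends only on the abstract extension $\Lambda\subset\Lambda'$ and may be disconnected. Its components cannot be taken separately, even for $n=0$: individual CM points on a modular curve of positive genus span an infinite-dimensional space.
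\end{enumerate}
\end{remark}

\subsection{Cycles with coefficients}
Suppose that $b\geq3$. Let $(L_a)$ and $(L_a^\vee)$ be dual bases of $\Lambda_\Q$, and define in $A^2(\X^2_\Lambda)$
\begin{equation}\label{proj}
\delta=\Delta-o\times1-1\times o+\pi_*(o^2),\qquad p=\delta-\sum_a\bar L_a\times\bar L_a^\vee .
\end{equation}
As a relative correspondence, $p$ is the orthogonal projector away from $1$, $o$ and the $\bar L_a$. It is a symmetric idempotent of trace $b$. Therefore the classical formula for the projection onto harmonic symmetric tensors in dimension $b$, which involves only permutations, contractions and insertions of $p$, defines a projector $\Pi_k$ on $(\X_\Lambda,p)^{\otimes k}$. It kills every external product having $p$ as a factor.

Any class $D\in\Pic X$ can be written as $u+x$, with $u\in\Lambda^\vee$ and $x\perp\Lambda$. Either $x=0$ and $D\in\Lambda$, or $x^2<0$. We have $p(\bar D)=\bar x$.

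\begin{definition}\label{cycles}
Let $u$ represent $\mu\in\Lambda^\vee/\Lambda$, and let $m>0$. Denote by $Z(m,\mu)$ the open and closed part of $\Pic_{\X_\Lambda/\M_\Lambda}$ on which $D=u+x$ with $x^2=-2m$. It is smooth, and $\iota:Z(m,\mu)\to\M_\Lambda$ is finite and unramified of codimension one. We set
\[ Z_k(m,\mu)=\iota_*\big(\Pi_k\,\bar x^{\times k}\big)\in A^{k+1}(\X^k_\Lambda). \]
\end{definition}

\subsection{Modular forms}
Let $\varrho_\Lambda$ be the Weil representation on $\C[\Lambda^\vee/\Lambda]$, in which $\tau\mapsto\tau+1$ acts on $\mathfrak e_\mu$ by $e^{\pi i\mu^2}$. A series with coefficients in a vector space is called modular if its image under every linear functional is. The case $k=0$ of our problem is the following.

\begin{theorem}[\cite{Bo}, \cite{McG}]\label{borcherds}
The series $-\lambda\,\mathfrak e_0+\sum Z_0(m,\mu)q^m\mathfrak e_\mu$ is modular of weight $b/2$ for $\varrho_\Lambda$.
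\end{theorem}

\begin{lemma}\label{sturm}
A modular form $G$ of weight $w$ for $\varrho_\Lambda$ is zero if its coefficients vanish for all $m\leq w/12$.
\end{lemma}
\begin{proof}
As $\varrho_\Lambda$ is unitary, $\|G\|^2/|\eta|^{4w}$ is a subharmonic function invariant under $\mathrm{SL}_2(\Z)$. It tends to zero at the cusp, so it vanishes by the maximum principle.
\end{proof}

Let $A$ be a negative definite even lattice and $g$ a homogeneous harmonic polynomial on $A_\C$. The series $\vartheta_{\mu,g}=\sum_{v\in\mu+A}g(v)q^{-v^2/2}$ are the components of a modular form of weight $\frac12\rk A+\deg g$ for the dual of $\varrho_A$. We write $\mathrm E_8$ for the negative definite $E_8$ lattice, and $\theta_g$ for its theta series.

\begin{theorem}[\cite{Wa}]\label{wald}
Every cusp form of level one and weight $w$ is equal to $\theta_g$ for some harmonic polynomial $g$ of degree $w-4$ on $\mathrm E_8\otimes\C$.
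\end{theorem}

For series $F_1,F_2$ to which weights $w_1,w_2$ are assigned, the Rankin--Cohen bracket is
\begin{equation}\label{rc}
[F_1,F_2]_i=\sum_{r=0}^i c_{i,r}F_1^{(r)}F_2^{(i-r)},\qquad c_{i,r}=(-1)^r\binom{w_1+i-1}{i-r}\binom{w_2+i-1}{r},
\end{equation}
where derivatives are taken with respect to $q\,d/dq$.

\subsection{Hilbert schemes of points}\label{hilb}
Let $\pi:S\to B$ be a smooth proper family of surfaces over a smooth base, with line bundles $D_1,D_2$, written additively. Over $S^{[n_1]}\times S^{[n_2]}$, let $Y_1,Y_2$ be the universal subschemes and $I_1,I_2$ their ideals. Define
\begin{align*}
U_i&=\pi_*\big(\O_{Y_i}\otimes\omega_\pi(-D_i)\big)^\vee,\\
N_{ij}&=R\pi_*(D_i-D_j)-\RHom_\pi\big(I_i,I_j(D_i-D_j)\big).
\end{align*}
A \emph{monomial} on $S^N$ is a class $\prod_J\Delta_{J*}(m_J)$, where $J$ runs over the blocks of a partition of $\{1,\dots,N\}$, $\Delta_J$ is the small diagonal, and the \emph{decoration} $m_J$ is a product of the classes $c_1(D_1)$, $c_1(D_2)$, $c_1(T_\pi)$, $c_2(T_\pi)$.

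\begin{lemma}\label{egl}
On $S^{[n_1]}\times S^{[n_2]}\times S^N$, consider a polynomial in the Chern classes of $U_i$ and $N_{ij}$, and of the pull-backs of $I_i$, $D_i$ and $T_\pi$ through the last $N$ factors. Its push-forward to $S^N$ is a sum of monomials, whose coefficients are universal polynomials in the push-forwards to $B$ of decorations.
\end{lemma}
\begin{proof}
This is the recursion of \cite[Proposition 3.1]{EGL}, which holds in Chow groups (cf.\ \cite[\S2]{Vo}) and, by \S\ref{conv}, over $B$. We recall it. The nested Hilbert scheme $S^{[n-1,n]}$ has degree $n$ over $S^{[n]}$, and it is the projectivisation of the universal ideal on $S^{[n-1]}\times S$. On it, the two universal ideals differ in $K$-theory by $\O(1)\otimes\O_\Delta$. Powers of $c_1(\O(1))$ push forward to Segre classes of the ideal. So one may trade a point of either Hilbert scheme for a new factor $S$, provided that Chern classes of the structure sheaves of diagonals are allowed in the polynomial. When no points are left, one applies Riemann--Roch to the diagonals and integrates out the new factors.
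\end{proof}

\section{Blown-up K3 surfaces}\label{blowups}

From now until the end of \S\ref{secmod}, we fix $\Lambda$ with $b\geq 3$, an integer $k\geq1$, and a linear functional $\ell:A^{k+1}(\X^k_\Lambda)\to\C$. We set $a(m,\mu)=\ell(Z_k(m,\mu))$.

\subsection{The family}
Start from $S_0=\X_\Lambda$ over $B_0=\M_\Lambda$. Let $B_{i+1}=S_i$, and let $S_{i+1}$ be the blow-up of the diagonal in $S_i\times_{B_i}S_i$. After $s$ steps, we obtain a smooth proper family $\pi:S\to B$ of K3 surfaces blown up $s$ times, with a contraction $\sigma:S\to X=\X_\Lambda\times_{\M_\Lambda}B$. We pull $o$ back to $S$ and normalise divisor classes by $\pi_*(o\bar D)=0$, as before. Since $o$ has degree one on the fibres of each $B_{i+1}\to B_i$, the map $A^*(\X_\Lambda^k)\to A^*(X^k)$ is injective. We extend $\ell$ to $A^{k+1}(X^k)$.

The Picard lattice of each fibre contains
\[ \hL=\Lambda\oplus\Z\varepsilon_1\oplus\dots\oplus\Z\varepsilon_s,\qquad\varepsilon_i^2=-1, \]
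and the canonical class $K=\sum\varepsilon_i$ is a characteristic vector.

\begin{lemma}\label{lattice}
For suitable $s$, there is an orthogonal decomposition
\[ \hL=M\oplus A,\qquad A=A_0\oplus\mathrm E_8\oplus\mathrm E_8, \]
where $M=\Z e_+\oplus\Z e_-$ with $e_\pm^2=\pm1$, where $K\in M$, and where $A_0$ is even and negative definite of rank at least $3$.
\end{lemma}
\begin{proof}
Consider any lattice of signature $(1,*)$ with a characteristic vector $K_1$, and integers $c\equiv c'\pmod 2$. Let $w_1$ be the sum of $K_1$ and a large even multiple of a positive vector. Adjoin $w_1^2-c$ vectors $\varepsilon_i$, and put $K=K_1+\sum\varepsilon_i$. As $w_1^2$ is large compared with $|w_1\cdot K_1|$, we can choose signs so that $w=w_1+\sum\pm\varepsilon_i$ satisfies
\[ w^2=c,\qquad w\cdot K=c',\qquad w\equiv K\pmod 2. \]

First take $(c,c')=(1,-3)$ and adjoin eight more vectors $\varepsilon_i$. Together with $w$, they span the lattice of a del Pezzo surface of degree one, in which $K^\perp\simeq\mathrm E_8$. We split off this $\mathrm E_8$ and repeat in its complement.

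Finally, in the complement of both copies, take $(c,c')=(0,2)$, adjoining as many vectors as we like. Then $w$ and $(K-w)/2$ span a unimodular lattice $M$ of signature $(1,1)$ containing $K$. It is odd, because $K$ is primitive and characteristic. Its orthogonal complement is even, because it is orthogonal to $K$.
\end{proof}

We fix such a decomposition, with $e_+\cdot H>0$. It identifies the discriminant forms of $\Lambda$, $A$ and $A_0$. A class $D$ on a fibre of $S$ can be written as
\[ D=\tfrac12K+\alpha e_++\beta e_-+v+x, \]
with $\alpha,\beta\in\frac12+\Z$, with $v=(v_0,v_1,v_2)\in A^\vee$, and with $x\perp\hL$. The number $R=-(v^2+x^2)/2$ is a non-negative integer, and Riemann--Roch gives
\begin{equation}\label{chi}
\chi(D)=\tfrac12(\alpha^2-\beta^2)-R+2-\tfrac18K^2 .
\end{equation}
The part of $\Pic_{S/B}$ with given $\alpha$, $\beta$, $v\in\mu+A$ and $x^2=-2m<0$ is $Z(m,\mu)\times_{\M_\Lambda}B$.

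Call $D$ \emph{exceptional} if both $D$ and $K-D$ are effective, or if $\chi(D)\geq1$ and exactly one of the two statements ``$D$ is effective'' and ``$\alpha>0$'' holds.

\begin{lemma}\label{exceptional}
The components $v_2$ of exceptional classes lie in a finite set $\Sigma=-\Sigma\subset\mathrm E_8$.
\end{lemma}
\begin{proof}
In the first case, $D$ is a subdivisor of the unique canonical divisor, which leaves finitely many classes in $\bigoplus\Z\varepsilon_i$. In the second case, one of $D$ and $K-D$ is effective. Since $H$ is nef and $K\cdot H=0$, the class $D-K/2$ is orthogonal to some point of the segment joining $H$ to $e_+$. Its projection to $\hL_\R$ has square at least $(D-K/2)^2\geq K^2/4-2$. The segment is compact and consists of positive vectors, so this projection is bounded.
\end{proof}

Vanishing to order four along $\Sigma$ imposes a bounded number of linear conditions on a polynomial. By Theorem \ref{wald}, we can therefore fix a homogeneous harmonic polynomial $g_*$ on the second copy of $\mathrm E_8$, whose derivatives of order at most three vanish on $\Sigma$, and such that $\theta_{g_*}\neq0$.

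\subsection{Harmonic weights}
Let $\nu$ be a variable of degree two, and let $\square_A$ be the Laplacian of $A_\C$.

\begin{definition}
A \emph{weight of level $N$} is a homogeneous polynomial $f(\nu,v)$ on $\C\times A_\C$, of degree $N-k$, which is divisible by $g_*(v_2)$ and is killed by
\[ \square=\square_A+4\nu\,\partial_\nu^2+2(b+2k)\,\partial_\nu . \]
Its series is
\[ \Theta_f=\sum_{m,\mu}\ \sum_{v\in\mu+A}a(m,\mu)\,f(-2m,v)\,q^{m-v^2/2}=\sum_{R\geq1}a_R\,q^R . \]
\end{definition}

\begin{lemma}\label{gamma}
A weight $f$ of level $N$ defines a correspondence $\Gamma_f$ over $B$ from $S^N$ to $X^k$, symmetric in the $N$ factors and lowering codimension by $N-k$. After any base change, it has the following properties.
\begin{enumerate}
\item It kills every external product in which one factor is $1$, or $c_1(T_\pi)$, or $\bar L$ with $L\in M$, or the diagonal $\Delta\subset S^2$.
\item We have $\Gamma_f(\bar D^{\times N})=f(x^2,v)\,\Pi_k\bar x^{\times k}$.
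\item If $v_2\in\Sigma$ and $j\leq3$, it kills $\gamma\times\bar D^{\times(N-j)}$ for every class $\gamma$ on $S^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi$ be the correspondence from $S$ to $(X,p)\oplus A_\C$ whose first component is $p\circ\sigma_*$, and whose second is dual to $y\mapsto\bar y$. It kills $1$, $c_1(T_\pi)$ and the classes in $M$. It sends $\bar D$ to $(\bar x,v)$, and $\phi^{\otimes2}(\Delta)$ is the sum of $p$ and the inverse of the form on $A$.

For a polynomial $\nu^ag(v)$, we apply $\phi^{\otimes N}$ and symmetrise. We then apply $\Pi_k$ to $k$ of the factors, the pairing of $(X,p)$ to $a$ pairs of factors, and the polarisation of $g$ to the others. Extending linearly defines $\Gamma_f$, and (2) follows.

Now insert $p$ in two of the factors. If both enter $\Pi_k$, we get zero. If they are paired with each other, we get the trace $b$. In the remaining non-zero cases, one pairing cancels against $p$. Counting these cases replaces $\nu^a$ by $2a(b+2k+2a-2)\nu^{a-1}$. Hence inserting $\Delta$ into $\Gamma_f$ gives $\Gamma_{\square f}/N(N-1)=0$, which completes (1).

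For (3), fill all but $j$ of the factors with $\bar D$. By the Leibniz rule, each resulting term contains a derivative of $g_*$ of order at most $j$, evaluated at $v_2$.
\end{proof}

\section{Relations from Quot schemes}\label{quot}

The aim of this section is to prove the following.

\begin{theorem}\label{bound}
There is a constant $C$ such that, for every $N$ and every weight $f$ of level $N$, either $\Theta_f=0$ or
\[ \operatorname{ord}_q\Theta_f\leq\max\big(C,\tfrac{N+2}{8}\big). \]
\end{theorem}

\subsection{The reduced virtual class}
Let $L\in M$ satisfy $L\cdot H>0$. Following \cite{MOP}, let $Q_c\to B$ be the relative Quot space of exact sequences
\[ 0\longrightarrow\E\longrightarrow\O^2\longrightarrow\F\longrightarrow0,\qquad\rk\E=2,\quad c_1(\E)=-L,\quad c_2(\E)=c. \]
It is proper over $B$; its boundedness can be checked on strata of $B$ over which $S$ is projective.

Consider the derived stack of such maps $\E\to\O^2$, with its determinant morphism to the derived Picard stack (\cite{STV}). We pull it back to the $\mathbb G_m$-gerbe over $B$ of line bundles of class $-L$. This gives a derived structure on $Q_c$, whose tangent complex over $B$ is the fibre of
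\[ \RHom(\E,\F)\longrightarrow H^2(\O)[-1]. \]
This complex lies in degrees $0$ and $1$. Indeed, $\Ext^2(\E,\F)$ is dual to $\Hom(\F,\E(K))=0$. Moreover, the map $\Ext^1(\E,\F)\to H^2(\O)$ is dual to $H^0(K)\to\Ext^1(\F,\E(K))$. If a non-zero $2$-form were in the kernel, then multiplication by it would extend to a map $\O^2\to\E(K)$. Taking determinants, $2K-L$ would be effective, contradicting $L\cdot H>0$.

Thus $Q_c$ has a virtual class of relative dimension $2c-L\cdot K+1$.

\subsection{The fixed loci}
Let $\mathbb G_m$ act on $\O^2$ with weights $(-1,0)$. Let $Z$ be a connected component of $\Pic_{S/B}$, with universal class $D_1$, and put $D_2=L-D_1$ and $\chi_i=\chi(D_i)$. Let $P_Z\to Z$ parametrise pairs of effective divisors $\mathcal C_1,\mathcal C_2$ in these classes, and write $[\mathcal C_i]=\bar D_i+h_i$, where $h_i$ comes from $P_Z$.

A fixed subsheaf has the form $I_1(-\mathcal C_1)\oplus I_2(-\mathcal C_2)$. Hence the fixed locus is the disjoint union of the spaces
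\[ F=P_Z\times_BS^{[n_1]}\times_BS^{[n_2]},\qquad n_1+n_2=c-D_1\cdot D_2 . \]
The case $n_1=n_2=0$ defines a class $[P_Z]^\vir$. With the notation of \S\ref{hilb}, define power series in $h_1,h_2$ by
\begin{align*}
\J(h_1,h_2)&=\frac{\eu_{h_1}(U_1)\,\eu_{h_2}(U_2)\,\eu_{h_1+1}(U_1)\,\eu_{h_2-1}(U_2)}{\eu_{1+h_1-h_2}(N_{12})\,\eu_{h_2-h_1-1}(N_{21})},\\
\J_0(h_1,h_2)&=\frac{\eu_{1+h_1-h_2}(R\pi_*(D_1-D_2))\,\eu_{h_2-h_1-1}(R\pi_*(D_2-D_1))}{\eu_{h_1+1}(R\pi_*D_1)\,\eu_{h_2-1}(R\pi_*D_2)} .
\end{align*}

\begin{lemma}\label{fixed}
When the equivariant parameter is set to $1$, we have
\[ [F]^\vir/\eu(N^\vir)=\J_0\,\J\cap\mathrm{pr}^*[P_Z]^\vir . \]
\end{lemma}
\begin{proof}
The fixed part of the tangent complex is that of the derived space of pairs of rank one subsheaves of $\O$ with total determinant $-L$. Rank one torsion-free sheaves are parametrised by the product of the derived Picard stack and the Hilbert scheme. Over this product, the maps $I_i(-\mathcal C_i)\to\O$ are governed by $\RHom_\pi(I_i,\O(\mathcal C_i))$, while the divisors are governed by $R\pi_*\O(\mathcal C_i)$. By duality, the cone of the natural map from the second complex to the first is $U_i(h_i)[-1]$. The excess intersection formula gives $[F]^\vir=\eu_{h_1}(U_1)\eu_{h_2}(U_2)\cap\mathrm{pr}^*[P_Z]^\vir$.

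Writing $\E=\E_1\oplus\E_2$, the moving part is the sum over $i\neq j$ of $\RHom_\pi(\E_i,\O)-\RHom_\pi(\E_i,\E_j)$, with weight $1$ for $i=1$ and $-1$ for $i=2$. It gives the other factors.
\end{proof}

Let $s_{ij}\in A^*(Z)$ be the push-forward of $h_1^ih_2^j\cap[P_Z]^\vir$, and let $s_{ij}^0\in\Q$ be its component in $A^0(Z)$.

\begin{lemma}\label{generic}
Suppose that neither $D_1$ nor $D_2$ is exceptional at the generic point of $Z$. If $x\neq0$, both classes have $\alpha>0$, and $(i,j)=(\ch_1-1,\chi_2-1)$, then $s^0_{ij}=1$. In all other cases $s_{ij}^0=0$.
\end{lemma}
\begin{proof}
We work at the geometric generic point, and may assume that $D_1$ and $D_2$ are effective. Then $H^2(D_i)=0$, so $P_Z$ is a product of two derived projective spaces over the derived Picard space. Their virtual classes are $h_i^{\dim H^1(D_i)}\cap[\,|D_i|\,]$, of dimension $\chi_i-1$. The derived Picard space has virtual codimension one over $B$. Its virtual class is $[Z]$ if $x\neq0$, and vanishes at the generic point if $x=0$. Finally, a non-exceptional class with $\chi\geq 1$ is effective exactly when $\alpha>0$.
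\end{proof}

\subsection{The extremal term}
The only integral that we need to evaluate is the following. For $y\in H^2(S,\C)$, let $\hat y$ be the class $\pi_*(y\cdot([Y_1]+[Y_2]))$ on $S^{[n_1]}\times S^{[n_2]}$.

\begin{proposition}\label{integral}
Let $S$ be a smooth projective surface with canonical class $K$ and line bundles $D_1,D_2$, and let $L=D_1+D_2$. If $y\cdot K=y\cdot L=0$, then
\[ \sum_{n_1,n_2}z^{n_1+n_2}\int_{S^{[n_1]}\times S^{[n_2]}}\J(0,0)\,(y\cdot D_2+\hat y)^N=(-y\cdot D_1)^N\,(1+4z)^{\xi/2}, \]
where $\xi=N+\frac12L\cdot(L+K)-3D_1\cdot D_2$.
\end{proposition}

We postpone the proof to Appendix \ref{app}.

\begin{proof}[Proof of Theorem \ref{bound}]
Let $R_0$ be the order of $\Theta_f\neq0$. Let $\alpha_0$ be the least positive element of $\frac12+\Z$ such that
\[ \chi_0:=\tfrac12\big(\alpha_0^2-\tfrac14\big)-R_0+2-\tfrac18K^2\geq1, \]
and set $L=K+2\alpha_0e_++e_-$. If $R_0$ exceeds a constant $C$, which we assume, then $L\cdot H>0$.

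\emph{The relation.} Define an equivariant divisor class $h$ on $Q_c$ by $c_1(\E)=-(\bar L+h+t)$, where $t$ is the equivariant parameter. Push the class
\[ h^{2\chi_0-2}\,c_2(\E)^{\times N}\cap[Q_c\times_BS^N]^\vir \]
forward to $S^N$. For all large $c$ the result has negative degree, so it is zero. We apply the localisation formula and set $t=1$. On $F$, the class $h$ restricts to $h_1+h_2$, and $c_2(\E)$ restricts to
\[ \psi=(\bar D_1+h_1+1)(\bar D_2+h_2)+[Y_1]+[Y_2]. \]
Let $\sum\Psi_{ij}h_1^ih_2^j$ be the push-forward of $(h_1+h_2)^{2\chi_0-2}\J_0\J\,\psi^{\times N}$ along the Hilbert schemes, summed over $n_1+n_2=c-D_1\cdot D_2$. By Lemma \ref{fixed},
\begin{equation}\label{relation}
\sum_Z\sum_{i,j}\iota_*(s_{ij}\Psi_{ij})=0\quad\text{in }A^*(S^N).
\end{equation}
We take the part of codimension $N+1$ and apply $\ell\circ\Gamma_f$.

\emph{The monomials which contribute.} By Lemma \ref{egl}, $s_{ij}\Psi_{ij}$ is a sum of monomials with coefficients in $A^*(Z)$. By Lemma \ref{gamma}(1), we may discard those having an undecorated block of size one or two. A block of size $d$ has codimension at least $2d-2$. So the remaining monomials of codimension at most $N+1$ are of two types:
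\begin{enumerate}
\item[(a)] external products of $N$ divisor classes;
\item[(b)] external products of divisor classes with one block of size at most three, of total codimension $N+1$.
\end{enumerate}
Again by Lemma \ref{gamma}(1), a divisor factor $\bar D_2$ may be replaced by $-\bar D_1$, and a divisor factor $c_1(T_\pi)$ by zero.

If $D_1$ or $D_2$ is exceptional at the generic point of $Z$, both types are killed by Lemma \ref{gamma}(3). Suppose that this is not the case. If $x=0$, type (a) is killed by Lemma \ref{gamma}(2), because $k\geq1$. Type (b) then needs a coefficient in $A^0(Z)$, which vanishes by Lemma \ref{generic}. If $x\neq0$, then $Z$ has codimension one, so only type (a) occurs, with a coefficient in $A^0(Z)$.

Let $\alpha,\beta,R$ be the invariants of $D_1$. Those of $D_2$ are $2\alpha_0-\alpha$, $1-\beta$ and $R$. Since $K,L\in M$, they determine all the intersection numbers among $D_1$, $D_2$ and $K$. By Lemma \ref{generic}, $Z$ contributes only if
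\begin{equation}\label{range}
0<\alpha<2\alpha_0,\qquad\chi_1\geq1,\qquad\chi_2\geq1 .
\end{equation}
Its contribution is then $f(x^2,v)\,\ell(\iota_*\Pi_k\bar x^{\times k})$ multiplied by
\[ \gamma_c(\alpha,\beta,R)=\text{the coefficient of }h_1^{\chi_1-1}h_2^{\chi_2-1}\text{ in }(h_1+h_2)^{2\chi_0-2}\,\Phi_c(h_1,h_2). \]
Here $\Phi_c\in\Q[[h_1,h_2]]$ is the coefficient of $\bar D_1^{\times N}$ in the push-forward of $\J_0\J\psi^{\times N}$, after the replacements above. It depends only on $c$ and $(\alpha,\beta,R)$. This description is also correct for exceptional classes, since $f(x^2,v)=0$ for them. Summing over $Z$, we find that \eqref{relation} gives
\begin{equation}\label{relation2}
\sum_{\alpha,\beta,R}a_R\,\gamma_c(\alpha,\beta,R)=0,
\end{equation}
where the sum is over the range \eqref{range}.

\emph{Only one term survives.} A non-zero term of \eqref{relation2} has $R\geq R_0$. By \eqref{chi}, \eqref{range} and the minimality of $\alpha_0$, both $\alpha$ and $2\alpha_0-\alpha$ are at least $\alpha_0$. Hence $\alpha=\alpha_0$, and $\chi_1,\chi_2\leq\chi_0$. On the other hand, $\gamma_c=0$ unless $\chi_1+\chi_2\geq2\chi_0$. This forces $R=R_0$ and $\beta=\frac12$. For these invariants, \eqref{relation2} reads
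\[ a_{R_0}\binom{2\chi_0-2}{\chi_0-1}\Phi_c(0,0)=0\quad\text{for all large }c. \]

\emph{Its value.} As $a_{R_0}\neq0$, some fibre of $S$ carries a class $D_1$ with these invariants. On this fibre, choose a complex cohomology class $y$ of degree two such that $y\perp M$, $y^2=0$ and $y\cdot D_1\neq0$. Integration against $y^{\times N}$ kills every monomial which is not of type (a), and performs the same replacements as above. Moreover, $\J_0(0,0)$ restricts to a sign independent of $c$. Proposition \ref{integral} therefore gives
\[ \sum_c\Phi_c(0,0)\,z^{c-D_1\cdot D_2}=\pm(1+4z)^{\xi/2}. \]
The left-hand side is a polynomial, so $\xi\geq0$. The component of $D_1$ in $M$ is $L/2$, whence $D_1\cdot D_2=L^2/4+2R_0$. Using $(L-K)^2=4\alpha_0^2-1$, we obtain
\[ 0\leq\xi=N-6R_0-\tfrac14\big((L-K)^2-K^2\big)=N-8R_0-2\chi_0+4\leq N-8R_0+2.\qedhere \]
\end{proof}

\section{Modularity}\label{secmod}

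\subsection{A criterion for modularity}
Let $\mathcal S_w$ denote the space of cusp forms of level one and weight $w$.

\begin{lemma}\label{criterion}
Let $F\in\C[[q]]$, and assign to it a positive integer weight $w$. For $d\in12\Z$, let $V_d$ be the span of the brackets $[F,\varphi]_i$, with $i\geq0$ and $\varphi\in\mathcal S_{d-2i}$. If $\dim V_d\leq d/8+O(1)$, then $F$ is a modular form of level one and weight $w$.
\end{lemma}
\begin{proof}
We may assume that $F\neq0$. The space $\mathcal S_d\oplus\mathcal S_{d-2}$ has dimension $d/6+O(1)$. So, for large $d$, there is a relation $F\varphi_0+[F,\varphi_1]_1=0$ with $\varphi_1\neq0$. This means that
\begin{equation}\label{ode}
F'=r_1F,\qquad r_1=\frac{\varphi_0+w\varphi_1'}{(d-2)\varphi_1}.
\end{equation}
Note that $r_1-\frac w{12}E_2$ is a meromorphic modular form of weight two, so the equation \eqref{ode} is invariant under $\mathrm{SL}_2(\Z)$ in weight $w$. Since $r_1=F'/F$ has no pole at $q=0$, the series $F$ converges for small $q$.

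We claim that every pole $\tau_0$ of $2\pi i\,r_1$ in the upper half-plane is simple, with a positive integer as residue. Suppose not. Write $F^{(i)}=r_iF$, so that $r_{i+1}=r_i'+r_1r_i$. The order of the pole of $r_i$ at $\tau_0$ is then strictly increasing in $i$. If $\varphi(\tau_0)\neq0$, it is also the order of the pole of $[F,\varphi]_i/F$, by \eqref{rc}. Now $E_4$ and $E_6$ do not both vanish at $\tau_0$. Taking for $\varphi$ the product of $\eta^{24}$ and a power of one of them, we find at least $d/6-O(1)$ values of $i$ for which such a $\varphi\in\mathcal S_{d-2i}$ exists. The corresponding brackets are linearly independent, which is a contradiction.

Thus $F$ extends holomorphically to the upper half-plane. By the invariance of \eqref{ode}, it transforms in weight $w$ by a character of $\mathrm{SL}_2(\Z)$. This character is trivial on $\tau\mapsto\tau+1$, whose conjugates generate the group.
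\end{proof}

\subsection{The generating series}

\begin{theorem}\label{modularity}
For $b\geq3$ and $k\geq1$, the series $\sum Z_k(m,\mu)q^m\mathfrak e_\mu$ is a cusp form of weight $b/2+k$ for $\varrho_\Lambda$.
\end{theorem}
\begin{proof}
Set $G_\mu=\sum_ma(m,\mu)q^m$. For a homogeneous harmonic polynomial $g$ on $A_0\otimes\C$, define
\begin{equation}\label{system}
F_g=\sum_\mu G_\mu\vartheta_{\mu,g}\in\C[[q]],
\end{equation}
with weight $w=b/2+k+\frac12\rk A_0+\deg g$. This is an integer, since $b+\rk A_0=s+4$, and $s=-K^2$ is a difference of two odd squares.

Let $g_1$ be harmonic of degree $d-2i-4$ on the first copy of $\mathrm E_8$. Put $T_0=-(\nu+v_0^2)/2$ and $T_1=-v_1^2/2$. We have
\[ \square(T_0^rg)=-2r(r+w-1)T_0^{r-1}g, \]
and likewise for $T_1^rg_1$, with $d-2i$ in place of $w$. It follows that
\[ f=g(v_0)\,g_1(v_1)\,g_*(v_2)\sum_rc_{i,r}T_0^rT_1^{i-r} \]
is a weight, where the $c_{i,r}$ are as in \eqref{rc}. Its level is $k+\deg g+\deg g_*+d-4$, independently of $i$, and $\Theta_f=\theta_{g_*}[F_g,\theta_{g_1}]_i$.

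By Theorem \ref{wald}, every element of $\theta_{g_*}V_d$ is thus the series of a weight of this level. By Theorem \ref{bound}, the non-zero elements have order at most $d/8+O(1)$, and so $\dim V_d\leq d/8+O(1)$. Lemma \ref{criterion} shows that $F_g$ is modular.

It remains to recover the $G_\mu$. We claim that, at each point $\tau$ of the upper half-plane, the vectors $(\vartheta_{\mu,g}(\tau))_\mu$ span $\C[\Lambda^\vee/\Lambda]$ as $g$ varies. If not, take $g=(y\cdot v)^j$ with $y^2=0$. We find that some non-zero theta function
\[ y\longmapsto\sum_\mu c_\mu\sum_{v\in\mu+A_0}q^{-v^2/2}e^{2\pi i\,y\cdot v} \]
vanishes on every isotropic line of $A_0\otimes\C$. As $\rk A_0\geq3$, the isotropic cone is irreducible and lies in no proper subspace. So a very general isotropic line is tangent to no proper abelian subvariety of $(A_0\otimes\C)/(A_0+\tau A_0)$, and has Zariski dense image. This proves the claim.

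By Cramer's rule, \eqref{system} now shows that the $G_\mu$ converge for small $q$ and extend holomorphically to the upper half-plane. The transformation laws of $F_g$ and $\vartheta_{\mu,g}$ give that of $\sum G_\mu\mathfrak e_\mu$. There is no constant term, and $\ell$ was arbitrary.
\end{proof}

Combining Theorems \ref{borcherds} and \ref{modularity} with Lemma \ref{sturm}, we get a bound which does not depend on the discriminant of $\Lambda$.

\begin{corollary}\label{uniform}
Let $b\geq3$ and $k\geq0$. Every $Z_k(m,\mu)$ is a linear combination of the $Z_k(m',\mu')$ with $m'\leq(b+2k)/24$, and of $\lambda$ if $k=0$.
\end{corollary}

\section{The tautological ring}\label{sectaut}

\subsection{Reducing the discriminant}
Let $W_{r,k}\subset A^{r+k}(\X^k_\Lambda)$ be the span of the classes
\begin{equation}\label{gens}
\lambda^{r-r'}\cdot\big(\delta^{\times a}\times\iota_*(\bar L_1\times\dots\times\bar L_{k-2a})\big)
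\end{equation}
and of their permutations. Here $\iota$ is the Noether--Lefschetz locus of any $\Lambda'$ with $\rk(\Lambda'/\Lambda)=r'\leq r$, and $L_i\in\Lambda'$.

\begin{proposition}\label{W}
The space $W_{r,k}$ is finite-dimensional.
\end{proposition}
\begin{proof}
We use induction on $r+k$, the case $r=0$ being clear. The classes \eqref{gens} with $r'<r$ or $a>0$, and their permutations, then span a finite-dimensional space $W'$. Let $W(d)$ be the sum of $W'$ and the span of the remaining classes with $|\disc\Lambda'|\leq d$.

The projection of $\Lambda'$ orthogonally to $\Lambda$ is a definite lattice $\Lambda'_\perp$ of rank $r$, of discriminant $\disc\Lambda'/\disc\Lambda$, and with bounded denominators. So only finitely many extensions $\Lambda\subset\Lambda'$ occur in $W(d)$, which is thus finite-dimensional. It is enough to show that $W(d)=W(d-1)$ for large $d$.

Let $|\disc\Lambda'|=d$. By Minkowski's theorem, the dual of $\Lambda'_\perp$ has a primitive vector of square $O(d^{-1/r})$. Its kernel is a primitive sublattice $\Lambda''\subset\Lambda'$ of corank one containing $\Lambda$. Write $\Lambda'=\Lambda''+\Z(u+x)$, with $u\in\Lambda''^\vee$, $x\perp\Lambda''$ and $x^2=-2m$. The square of our dual vector is $-1/2m$. Hence $m>(22+2k)/24$ when $d$ is large. Note that $d=2m\,|\disc\Lambda''|$.

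By multilinearity, we have to consider the push-forward from $\M_{\Lambda'}$ of
\[ \bar x^{\times j}\times\bar L_{j+1}\times\dots\times\bar L_k,\qquad L_i\in\Lambda''. \]
Let $\mu$ be the class of $u$. The divisor $Z(m,\mu)$ of $\M_{\Lambda''}$ is the disjoint union of $\M_{\Lambda'}$ and of loci attached to proper overlattices of $\Lambda'$. Modulo $W(d-1)$, we may therefore push forward from $Z(m,\mu)$ instead.

Let $p$ and $\Pi$ now be the projectors for $\Lambda''$. The class $\bar x^{\times j}$ is a linear combination of permutations of the classes $p^{\times a}\times\Pi_{j-2a}\bar x^{\times(j-2a)}$. We apply Corollary \ref{uniform} for $\Lambda''$ to each of them, and then expand $\Pi$ and $p$ using \eqref{proj}. After push-forward to $\M_\Lambda$, the terms which contain $\lambda$ or $\delta$ lie in $W'$. The others come from divisors $Z(m',\mu')$ with $m'<m$, so they lie in $W(d-1)$.
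\end{proof}

\begin{theorem}\label{finite}
The ring $R^*(\X^n_\Lambda)$ is finite-dimensional.
\end{theorem}
\begin{proof}
It is spanned by the classes $\iota_*\gamma$ of Definition \ref{taut}, and these vanish in codimension greater than $2n+19$. The $\kappa$-classes of codimension zero are constants, and one of codimension $c\geq1$ has at most $c+2$ factors. Hence the number of factors in $\gamma$, counting those inside the $\kappa$-classes, may be bounded in terms of $n$.

Let $k$ be the number of divisor classes $\bar L_i$ among these factors, and let $l$ be the number of $\kappa$-classes. Then $\iota_*\gamma$ is obtained from $\iota_*(\bar L_1\times\dots\times\bar L_k)$ as follows. We pull back along a map $\X_\Lambda^{n+l}\to\X_\Lambda^k$ given by coordinate projections, multiply by diagonals and by copies of $o$ and $\lambda$, and push forward to $\X_\Lambda^n$. Only finitely many such operations occur. Thus $R^*(\X_\Lambda^n)$ lies in a finite sum of images of the spaces $W_{r,k}$, and we conclude by Proposition \ref{W}.
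\end{proof}

\subsection{Final remarks}
Finite-dimensionality of the span of the $Z_k(m,\mu)$ for each lattice separately would not be enough for the proof of Proposition \ref{W}, since infinitely many lattices $\Lambda''$ occur there. This is why we pass through modularity: the constants of \S\ref{blowups} and \S\ref{quot} depend on the lattice, while the bound of Corollary \ref{uniform} depends only on its rank.

Our argument does not decide whether $R^*(\X^n_\Lambda)$ injects into cohomology. It also makes essential use of the family of surfaces, so it does not apply to cycles with coefficients on orthogonal Shimura varieties of large dimension.

\appendix
\section{Proof of Proposition \ref{integral}}\label{app}

Put $C_i=K-D_i$, so that $U_i$ is dual to the tautological bundle $\O(C_i)^{[n_i]}$. For arbitrary $S$, $C_1$, $C_2$ and $y\in H^2(S,\C)$, consider
\[ \mathcal Z=\sum_{n_1,n_2}z^{n_1+n_2}\int_{S^{[n_1]}\times S^{[n_2]}}\J(0,0)\exp(\hat y). \]
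Let $\zeta=\sqrt{1+4z}$. We claim that
\begin{equation}\label{logZ}
\log\mathcal Z=\Big(\tfrac12\sum_iC_i\cdot(C_i+K)-2C_1\cdot C_2\Big)\log\zeta+\frac{\zeta-1}2\,y\cdot(C_1-C_2).
\end{equation}
This implies the proposition. Indeed, the coefficient of $\log\zeta$ equals $\frac12L\cdot(L+K)-3D_1\cdot D_2$. Moreover, if $y\cdot L=0$, then
\[ y\cdot D_2+\tfrac12(\zeta-1)\,y\cdot(C_1-C_2)=-\zeta\,y\cdot D_1 . \]
It only remains to take the part of degree $N$ in $y$ of $\exp(y\cdot D_2)\mathcal Z$.

By Lemma \ref{egl}, the coefficients of $\mathcal Z$ are universal polynomials in $c_2(S)$ and the intersection numbers among $K,C_1,C_2,y$. This holds for disconnected $S$ too, and $\mathcal Z$ is multiplicative under disjoint unions. Hence $\log\mathcal Z$ is linear in these numbers.

If $C_i=0$ and $n_i>0$, then $U_i^\vee$ has a nowhere vanishing section, so $\eu_0(U_i)=0$. Thus $\mathcal Z=1$ when $C_1=C_2=0$, and only the numbers involving $C_1$ or $C_2$ appear in $\log\mathcal Z$. To find their coefficients, it suffices to check \eqref{logZ} when each $C_i$ is either zero or a fixed smooth rational curve $C$, with $d=C^2$ and $y\cdot C$ arbitrary. Note that $K\cdot C=-2-d$.

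If $C_i=C$, the tautological section of $U_i^\vee$ vanishes on $C^{[n_i]}={\bf P}^{n_i}$. Therefore $\eu_0(U_i)=(-1)^{n_i}[{\bf P}^{n_i}]$. Let $x_i$ be the hyperplane class, and write $[x]$ for the line bundle of class $x$. The resolution of the universal divisor gives, in the $K$-theory of ${\bf P}^{n_i}$,
\begin{equation}\label{curve}
\O_{{\bf P}^1}(j)^{[n_i]}=(j+1)+(n_i-j-1)[-x_i].
\end{equation}
In particular, $U_i=(d+1)+(n_i-d-1)[x_i]$. We shall use the Lagrange--B\"urmann formula
\[ \sum_nz^n\operatorname{Res}_{x=0}\frac{u(x)\,dx}{P(x)^{n+1}}=\frac{u(x(z))}{P'(x(z))},\qquad P(x(z))=z, \]
for $P_1=x(x+1)$ and $P_2=x(x-1)$. Here
\[ x_1(z)=-x_2(z)=\tfrac12(\zeta-1),\qquad P_1'(x_1(z))=-P_2'(x_2(z))=\zeta . \]

\subsection{The case of one curve}
Let $(C_1,C_2)=(C,0)$, so that only $n_2=0$ contributes. Then $N_{21}=U_1^\vee$, and $N_{12}$ is dual to $\O(K+C)^{[n_1]}$. By \eqref{curve}, $N_{12}=-1+(n_1+1)[x_1]$. Since $\eu_{-1}(U_1^\vee)=(-1)^{n_1}\eu_1(U_1)$, we get
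\[ \J(0,0)=(x_1+1)^{-n_1-1}\cap[{\bf P}^{n_1}]. \]
As $\hat y$ restricts to $(y\cdot C)x_1$, it follows that $\mathcal Z=\zeta^{-1}\exp\big((y\cdot C)\,x_1(z)\big)$.

For $(C_1,C_2)=(0,C)$, the same computation gives
\[ \J(0,0)=-(x_2-1)^{-n_2-1}\cap[{\bf P}^{n_2}],\qquad\mathcal Z=\zeta^{-1}\exp\big((y\cdot C)\,x_2(z)\big). \]
Both results agree with \eqref{logZ}.

\subsection{The case of two equal curves}
Let $C_1=C_2=C$. In the $K$-theory of $C$, the class $1-\O_C(C)$ is $-d$ times the class of a point. Hence, on ${\bf P}^{n_1}\times{\bf P}^{n_2}$,
\[ \RHom_S(\O_{Y_1},\O_{Y_2})=\RHom_C\big(\O_{Y_1},\O_{Y_2}\otimes(1-\O_C(C))\big)=-d\,(1-[x_1])(1-[-x_2]). \]
Combining this with \eqref{curve}, we find
\begin{align*}
N_{12}&=\big(\O(K)^{[n_1]}\big)^\vee+\O^{[n_2]}-\RHom_S(\O_{Y_1},\O_{Y_2})\\
&=(n_1+1)[x_1]+(n_2-d-1)[-x_2]+d\,[x_1-x_2],
\end{align*}
and symmetrically for $N_{21}$. After cancellation,
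\[ \J(0,0)=-(x_1+1)^{-n_1-1}(x_2-1)^{-n_2-1}(1+x_1-x_2)^{-2d}\cap[{\bf P}^{n_1}\times{\bf P}^{n_2}]. \]
We apply the Lagrange--B\"urmann formula in each variable. Since $1+x_1(z)-x_2(z)=\zeta$ and $x_1(z)+x_2(z)=0$, we obtain $\mathcal Z=\zeta^{-2-2d}$. This agrees with \eqref{logZ}, and completes the proof.\qed

\end{document}
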